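\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathpazo}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{parskip}
\usepackage[shortlabels]{enumitem}
\setlist{itemsep=0ex,topsep=0ex,parsep=0.4ex}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\ev}{\mathbb{E}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\la}{la}
\DeclareMathOperator{\capa}{cap}

\title{Linear arboricity of directed graphs of polylogarithmic degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

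\begin{document}
\maketitle

\begin{abstract}
In 1987, Nakayama and P\'eroche conjectured that every directed $d$-regular graph can be decomposed into $d+1$ collections of vertex-disjoint directed paths. This is the directed form of the Linear Arboricity Conjecture. We prove it for all directed graphs on $n$ vertices with $d\ge(\log n)^C$, where $C$ is an absolute constant. The number $d+1$ is optimal, and previous general bounds exceeded it by a power of $d$. Our proof splits the bipartite double cover into expanders and a sparse remainder, and removes random matchings whose cycles are merged inside the expanders.
\end{abstract}

\section{Introduction}

In the nineteenth century, Walecki showed that complete graphs of odd order decompose into Hamilton cycles. The directed version of this result is due to Tillson \cite{Til}, and K\"uhn and Osthus \cite{KO} extended it to all dense regular directed graphs that expand robustly. An arbitrary directed $d$-regular graph\footnote{Unless stated otherwise, directed graphs have no loops or parallel edges, but may have cycles of length $2$. All paths and cycles in them are directed.} need not even be connected, but it still decomposes into $d$ cycle-factors. Christoph, Dragani\'c, Gir\~ao, Hurley, Michel, and M\"uyesser \cite{C1} used entropy to show that a random cycle-factor has $\cO((n\log d)/d)$ cycles on average. One motivation for their work was the problem of controlling all factors of a decomposition at once.

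A \emph{linear forest} is a collection of vertex-disjoint paths, and the \emph{linear arboricity} $\la(D)$ is the least number of linear forests that partition the edges of $D$. The Linear Arboricity Conjecture \cite{AEH} asserts that an undirected graph of maximum degree $\Delta$ has linear arboricity at most $\lceil(\Delta+1)/2\rceil$. Nakayama and P\'eroche \cite{NP} conjectured that $\la(D)=d+1$ for every directed $d$-regular graph $D$. The complete directed graphs on three and five vertices are exceptions, and no others are expected \cite{HLBS}. We prove this conjecture as soon as the degree is polylogarithmic.

\begin{theorem}\label{thm:main}
There is a constant $C$ with the following property. If $D$ is a directed graph on $n\ge3$ vertices with all in-degrees and out-degrees at most $d$, and $d\ge(\log n)^C$, then $\la(D)\le d+1$.
\end{theorem}

A linear forest has fewer than $n$ edges, so equality holds if $D$ is $d$-regular. For smaller degrees, the theorem gives $\la(D)\le d+(\log n)^{\cO(1)}$.

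Alon \cite{Alon} proved that $\la(D)\le(1+o(1))d$, and the error term was later reduced to a power of $d$ \cite{AS}. We are not aware of an earlier bound for directed graphs with an error term below $\sqrt d$, even for $d$ linear in $n$. Much more is known for undirected graphs. Lang and Postle \cite{LP} obtained the error term $\cO(\sqrt\Delta\log^4\Delta)$, the authors of \cite{C1} obtained $\cO(\log n)$ in \cite{C2}, and Chen, Folz, and Shan \cite{CFS} very recently proved the conjecture for all large $\Delta$. The method of \cite{C2} rotates paths, which reverses their direction, and it does not apply to directed graphs. The directed statement implies the undirected one for even $\Delta$, by taking a balanced orientation. Unlike \cite{CFS}, we need the degree to grow with $n$.

The $d+1$ spanning linear forests in a decomposition of a $d$-regular graph have $n$ paths in total. This gives the following.

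\begin{corollary}\label{cor:paths}
If $d\ge(\log n)^C$, then the vertices of every directed $d$-regular graph on $n\ge 3$ vertices can be partitioned into at most $n/(d+1)$ paths.
\end{corollary}

This is tight for disjoint unions of complete directed graphs. It was known for $d=\Omega(n)$ by work of Lo, Patel, and Y{\i}ld{\i}z \cite{LPY}, while \cite{C1} gives $\cO((n\log d)/d)$ paths for all $d$. The undirected statement was conjectured by Magnant and Martin \cite{MM} and has now been proved \cite{MMp}.

Section~\ref{sec:tools} collects our tools. Section~\ref{sec:main} begins with an overview and then proves Theorem~\ref{thm:main}. Section~\ref{sec:open} contains open problems.

\section{Rounding, flows, and expansion}\label{sec:tools}

\textbf{Notation.} Throughout, $n$ is large and $L=\log n$. \emph{With high probability} means with probability $1-n^{-\omega(1)}$, so we may take union bounds over polynomially many events. We write $a\ll b$ if $a\le(b/L)^{C'}$ for a sufficiently large absolute constant $C'$, and choose these constants from right to left. We omit roundings that do not matter. The set of edges with exactly one end in $S$ is $\partial S$, the number of edges inside $S$ is $e(S)$, and $x(E)=\sum_{e\in E}x_e$. Matrix norms are operator norms, $\sigma_2$ is the second largest singular value, and $D_a$ is the diagonal matrix with diagonal $a$.

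We use the inequalities of Chernoff, Azuma, and Freedman, including their matrix versions \cite{Tro}. In particular, if $X_1,X_2,\dots\in[0,s]$ are revealed in order and their conditional expectations sum to at most $M$, then with high probability
\begin{equation}\label{eq:chern}
\textstyle\sum_iX_i\le2M+sL^2.
\end{equation}

Call a random vector $\xi\in\{0,1\}^N$ a \emph{rounding} of $a$ if it is the final value of a finite martingale in $[0,1]^N$ that starts at $a$ and changes at most two coordinates in each step. For example, a uniformly random subset of a given size is a rounding of its mean. The next lemma is a crude relative of a result of Harvey and Olver \cite{HO}.

\begin{lemma}\label{lem:conc}
Let $\xi$ be a rounding of $a\in[0,1]^N$, where $N\le n$. Let $A_1,\dots,A_N$ be positive semidefinite matrices of order at most $n$ with $\|A_u\|\le\theta$ and $\|\sum_uA_u\|\le s$, where $\theta\le s$. Then with high probability $\|\sum_u(\xi_u-a_u)A_u\|\le L^2\sqrt{\theta s}$.
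\end{lemma}

\begin{proof}
Let $V_u$ be the sum of the conditional variances of the steps of coordinate $u$. At any time, the remaining part of this sum has conditional expectation at most $1/4$, and each step contributes at most $1$. Hence $\pr(V_u>2i)\le4^{-i}$, and with high probability $V_u\le L^2$ for all $u$. We have $(A+A')^2\preceq2A^2+2A'^2$ and $A_u^2\preceq\theta A_u$. So the matrix martingale has predictable quadratic variation at most $2\theta sL^2$ and increments at most $2\theta$. Apply the matrix Freedman inequality.
\end{proof}

\begin{lemma}\label{lem:sub}
Let $P$ be a non-negative matrix with at most $n$ rows and columns, entries at most $\theta\le1$, and row and column sums at most $s$, where $s\ge1$. Let $\xi$ and $\xi'$ be roundings of $a$ and $a'$, indexed by the rows and the columns and not necessarily independent. Then with high probability, up to an error of $2L^2s^2\sqrt\theta$,
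\begin{itemize}
\item $P\xi'$ and $P^T\xi$ agree with $Pa'$ and $P^Ta$ in every coordinate, and
\item $D_\xi PD_{\xi'}$ has the same squared singular values as $D_a^{1/2}PD_{a'}^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
The first claim is the scalar case of Lemma~\ref{lem:conc}. The same lemma bounds $\|P^T(D_\xi-D_a)P\|$ and $\|P(D_{\xi'}-D_{a'})P^T\|$ by $L^2s^2\sqrt\theta$. By Weyl's inequality, the first bound lets us replace $D_\xi$ by $D_a^{1/2}$, and the second then lets us replace $D_{\xi'}$ by $D_{a'}^{1/2}$.
\end{proof}

The proof also allows $a$ and $a'$ to be random, provided each vector is a rounding conditionally on its mean. Next, we record a form of the max-flow min-cut theorem.

\begin{lemma}\label{lem:flow}
Let a bipartite graph with sides $V^+$ and $V^-$ have capacities $c_e,u_v\ge0$ and demands $b_v$. Suppose that $|b(S\cap V^+)-b(S\cap V^-)|\le c(\partial S)+u(S)$ for every vertex set $S$. Then there are real numbers $\delta_e$ with $|\delta_e|\le c_e$ and $|\sum_{e\ni v}\delta_e-b_v|\le u_v$ for all $e$ and $v$.
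\end{lemma}

\begin{corollary}\label{cor:fix}
Let $P$ be a non-negative square matrix with row and column sums $1\pm\theta$ and $\sigma_2(P)\le1-\gamma$, where $\theta\le\gamma/10$. Then $P$ can be made doubly stochastic by multiplying each entry by a factor $1\pm3\theta/\gamma$.
\end{corollary}

\begin{proof}
The Laplacian of the corresponding bipartite graph has second eigenvalue at least $\gamma-\theta$. So a cut whose smaller side has $k$ vertices has weight at least $(\gamma-\theta)k/2$, while the demand across it is at most $\theta k$. Apply Lemma~\ref{lem:flow} with $u=0$.
\end{proof}

Finally, we need three standard facts \cite{Moh1,Moh2} about a weighted graph with weighted degrees at most $1$.
\begin{enumerate}[(F1)]
\item If every set $S$ of at most half of the vertices has boundary weight at least $h|S|$, then the second Laplacian eigenvalue is at least $h^2/2$.
\item If every set $S$ spans weight at most $(1-h)|S|/2$, then the adjacency matrix has norm at most $1-h^2/2$.
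\item If there is an orientation with weighted out-degrees at most $h$, then this norm is at most $2\sqrt h$.
\end{enumerate}
We also use Karger's bound \cite{KS}: if a weighted graph on $N$ vertices has minimum cut $\lambda>0$, then for every integer $j\ge1$ it has at most $N^{2j}$ cuts of weight at most $j\lambda$.

\section{Decompositions into linear forests}\label{sec:main}

We first reduce to regular graphs. Add edges to the given graph to get a $d$-regular multigraph, possibly with loops. Take $d+1$ copies of the given graph indexed by $\mathbb Z_{d+1}$. Whenever $k$ edges were added from $v$ to $w$, join $(v,i)$ to $(w,i+1),\dots,(w,i+k)$ for all $i$. The result is simple and $d$-regular, and has $(d+1)n$ vertices. After adjusting $C$, we may therefore assume that $D$ is $d$-regular on $n$ vertices. We fix
\[
\eps=10^{-3},\quad\beta=L^{-2},\quad K=L^{10},\quad\mu=L^{12},\qquad
\frac1d\ll\frac1\rho\ll\frac1{r_*}\ll\zeta\ll\ph\ll\frac1\Lambda\ll\psi\ll\frac1\mu,
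\]
where all parameters in the last chain except $d$ are fixed powers of $L$.

Let $B$ be the bipartite graph with vertices $v^+$ and $v^-$ for each $v\in V(D)$, and an edge $u^+w^-$ for each edge $uw$ of $D$. We identify the edges of $B$ and $D$. Our task is to split $B$ into $d+1$ matchings, the \emph{colours}, none of which contains a cycle of $D$. Each vertex of $B$ is missed by exactly one colour. We think of this as a \emph{token} that the vertex can spend once.

We remove random matchings one at a time with almost uniform marginals, so that the remaining graph continues to resemble $B$. Beforehand, we split $B$ into expanders, called hubs, and a sparse remainder. The sparse edges of a colour are chosen from an acyclic random sample. Inside each hub, we then choose the matching so that all paths through the hub are joined together. A large hub therefore needs at most one break per colour, and it has enough tokens to pay for this. Small hubs are linked to large ones by a few random walks.

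Hubs with about $d$ vertices on each side have no tokens to spare. However, if a colour enters such a hub once more than it leaves, then it spends a token on only one side. We create such imbalances using random electrical currents. This succeeds unless the hub is almost disconnected from the rest of $B$, and we treat those hubs separately. Finally, the last few colours are provided by an absorber.

\subsection{Hamilton cycles with prescribed marginals}

The following lemma does the joining. We use random layers, as in \cite{Alon}, together with a chain of switches that is set by an Euler tour. The latter idea appears in the undirected setting in work of Wang and Yu \cite{WY}. See also \cite{BJ} for Hamilton cycles in regular sublinear expanders.

\begin{lemma}\label{lem:ham}
Let $\theta\ll\delta\ll\gamma\le1$. Let $P$ be a non-negative $N\times N$ matrix with $N\le n$, entries at most $\theta$, row and column sums $1\pm\theta$, and $\sigma_2(P)\le1-\gamma$. Then there is a random Hamilton cycle in the support of $P$ whose permutation matrix $\Pi$ satisfies the following: every row and column of $\ev\Pi-P$ has absolute sum at most $\delta$.
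\end{lemma}

\begin{proof}
By Corollary~\ref{cor:fix}, we may assume that $P$ is doubly stochastic, with entries at most $2\theta$ and $\sigma_2(P)\le1-\gamma/2$. Let $t=\lceil10L/\gamma\rceil$. Every product of at least $t$ factors from $\{P,P^T\}$ has entries $(1\pm\frac12)/N$. Choose $k$ with $\theta\ll1/k\ll\delta$, and let $q=\lfloor N/k\rfloor$. The \emph{load} of a set $Z$ is $\ell(Z)=\max_v\sum_{z\in Z}(P_{vz}+P_{zv})$.

A \emph{connection} from $a$ to $b$ is a random walk from $a$ of length $4t$ or $4t+1$, with each step prescribed to follow $P$ or $P^T$, conditioned to end at $b$. The probability that an inner position is occupied by $v$ is at most three times the corresponding probability for the unconditioned walk from the nearer end. So each inner position lies in $Z$ with probability at most $3\ell(Z)$. Two inner positions cut the walk into three pieces, one of length at least $t$, so they coincide with probability at most $6\theta$. Hence, while the vertices chosen so far have load at most $1/(100t)$, we can condition the inner vertices to be distinct and new. This at most doubles any probability.

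Choose disjoint sets $A$, $A'$, and $A''$ of sizes $q$, $q$, and $q-1$ uniformly at random. In a first stage, connect each vertex of $A''$ to itself, with $4t$ alternating steps. This gives vertices $x_i,y_i$ for $i\in\mathbb Z_{2t}$ and edges $x_iy_i$ and $x_iy_{i+1}$. In a second stage, add directed connections from $y_i$ to $x_{i+1}$ for $1\le i\le2t-2$. We call the result a \emph{switch}, with inputs $x_1,x_{2t}$ and outputs $y_{2t-1},y_{2t}$. Using all edges $x_iy_i$ covers it by two paths, from $x_1$ to $y_{2t-1}$ and from $x_{2t}$ to $y_{2t}$. Using all edges $x_iy_{i+1}$ covers it by two paths with the opposite pairing.

Still in the second stage, put the switches in a row and connect one output of each to an input of the next. Connect $A'$ bijectively to the $q$ remaining inputs, and the $q$ remaining outputs bijectively to $A$. Let $W$ be the set of all vertices used. We choose the lengths of the connections so that $q$ divides $N-|W|$.

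Suppose a stage starts with the used set $Z$. Each vertex of $Z$ is an end of at most two of its connections. So the conditional probabilities that a fixed vertex gets used sum to $\cO(t\ell(Z))$. Initially $\ell(Z)=\cO(1/k)$ with high probability. By \eqref{eq:chern}, the construction succeeds with high probability and gives $\ell(W)=\cO(\ell)$, where $\ell=t^2/k$. Moreover, each vertex lies in $W$ with probability $\cO(\ell)$.

Partition the vertices outside $W$ uniformly at random into layers of size $q$. Add $A$ as the first layer and $A'$ as the last. We have $|W|\le N\ell(W)$, and deleting rows or columns does not increase singular values. So by Lemma~\ref{lem:sub}, the submatrix of $(N/q)P$ between two consecutive layers has row and column sums $1\pm\cO(\ell)$ and $\sigma_2\le1-\gamma/3$. Correct it by Corollary~\ref{cor:fix}, and choose a random perfect matching with these marginals by Birkhoff's theorem.

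We obtain $q$ disjoint paths from $A$ to $A'$. Contracting the switches now gives a connected directed multigraph with all in-degrees and out-degrees $2$. Setting the switches according to an Euler tour yields a Hamilton cycle. We condition on all the above events of high probability.

Two distinct vertices $u,w$ lie in consecutive layers, in this order, with probability at least $(1-\cO(\ell))q/N$. Hence $\ev\Pi_{uw}\ge(1-\cO(\ell/\gamma))P_{uw}$. Since both matrices are doubly stochastic, the lemma follows.
\end{proof}

\subsection{An absorber for the last colours}

\begin{lemma}\label{lem:cover}
Let $\eta\le1/10$ and $\theta\le\eta^2/100$. Let $U$ be a set of vertices in a bipartite multigraph. Suppose that every vertex has $(1\pm\theta)\eta\Delta$ edges to $U$ and $(1\pm\theta)(1-\eta)\Delta$ other edges. Then there is a random matching that covers all vertices outside $U$, contains each edge not inside $U$ with probability $(1\pm3\theta/\eta)/\Delta$, and misses each vertex of $U$ with probability at least $\eta/2$.
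\end{lemma}

\begin{proof}
Give weight $1/\Delta$ to edges outside $U$ and weight $0$ to edges inside $U$. Each vertex outside $U$ now lacks weight $\eta\pm\theta$, which we spread evenly over its edges to $U$. Vertices of $U$ receive total weight at most $1-\eta/2$. This fractional matching is an average of matchings.
\end{proof}

\begin{lemma}\label{lem:abs}
Let $G$ be a loopless directed $d$-regular multigraph on $n$ vertices with multiplicities at most $3\mu$. Fix polynomially many edge sets $E$ and polynomially many vertex sets $A$ with $|A|\ge d/2$. Then $G$ has a spanning subgraph $R$ with the following properties.
\begin{enumerate}[(a)]
\item All in-degrees and out-degrees of $R$ are $\rho$ or $\rho-1$. The value $\rho-1$ occurs for at most $2|A|/L$ vertices of each $A$.
\item $R$ contains at most $2|E|/L+L^2$ edges of each $E$.
\item If $J\subseteq G-R$ has in-degrees and out-degrees at most $r_*$, then $\la(R\cup J)\le\rho+r_*$.
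\end{enumerate}
\end{lemma}

\begin{proof}
Take $1/d\ll\eta'\ll1/\rho\ll\eta\ll1/r_*$ and $p=\rho L^2/\eta$. Independently, put each vertex into at most one of the sets $U_0,\dots,U_{3r_*}$ and $U'_1,\dots,U'_\rho$. It joins each $U_j$ with probability $\eta$ and each $U'_i$ with probability $\eta'$. Let $U=\bigcup_jU_j$. Also give each vertex a random label in $\mathbb Z_p$. Form $G_0$ by keeping each edge from a label $i$ to the label $i+1$ with probability $1/L$.

With high probability, the numbers of edges of $G_0$ from or to a vertex with other end in any of these sets have relative error $\ll\eta'$ from their means. This remains true after deleting $\rho$ edges at each vertex. Apply Lemma~\ref{lem:cover} to the bipartite double cover of $G_0$ to remove $\rho$ matchings in turn. The $i$-th one misses only copies of vertices of $U'_i$, except that for the last one we first delete $U$. Let $R$ be their union.

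Then (a) and (b) hold with high probability, and all vertices of $U$ have degrees $\rho-1$. Fix a vertex $v$ and a set $U_j$. All but two of the matchings join $v^+$ to $U_j$ with conditional probability $(1\pm\cO(\eta'))\eta$, and likewise for $v^-$. So we may assume that $v$ has $(1\pm\eta^4)\eta\rho$ edges of $R$ to $U_j$, and as many from $U_j$.

To prove (c), add dummy edges to make $J$ exactly $r_*$-regular, allowing loops, and split it into $r_*$ permutations. Split each permutation into three classes as follows. On each cycle of length at least $2$, two fixed edges get a random pair of distinct classes. All other edges get independent random classes. This gives $F_1,\dots,F_{3r_*}$, each consisting of paths, possibly trivial, and dummy loops. A vertex starts a path of $F_j$ with probability $2/3$, ends one with probability $2/3$, and is a trivial path with probability at least $1/3$.

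We extend $F_1,F_2,\dots$ in turn by unused edges of $R$. Give the paths of $F_j$ independent random labels in $\mathbb Z_{p'}$, where $p'=L^2/\eta^2$. For each $i$, consider the unused edges of $R$ from the ends of paths with label $i$ to the starts of paths with label $i+1$. By Azuma's inequality, with high probability Lemma~\ref{lem:cover} applies to this bipartite graph, with the set $U_j$ and $\Delta=2\rho/(3p')$. Moreover, each end has at least $\eta\Delta/3$ edges to trivial paths in $U_j$.

Choose the $p'$ matchings independently, and follow the resulting structure from an end with label $1$. In any two consecutive steps, we stop with conditional probability at least $\eta^2/12$. So with high probability no cycle is formed. Deleting the dummy edges leaves a linear forest.

Each $v^\pm$ is covered by $r_*$ of the $F_j$. In the other $2r_*$ extensions it uses an edge of $R$, except possibly in the $j$-th if $v\in U_j$. So the rest of $R$ has degrees at most $\rho'=\rho-2r_*$, and at most $\rho'-1$ on $U_0$. Each vertex still has at least $\eta\rho/2$ edges to $U_0$.

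By K\"onig's theorem, the edges from label $i$ to label $i+1$ in $\mathbb Z_p$ have a proper colouring with $\rho'$ colours. Permute these colours at random, independently for each $i$. When following a fixed colour, we stop in any two consecutive steps with conditional probability at least $\eta/(2\rho)$. So with high probability each colour is a linear forest. We have used $3r_*+\rho'=\rho+r_*$ forests.
\end{proof}

\subsection{Blocks}

A \emph{block} is a non-empty set $T\subseteq V(B)$ with $|T|\le2.5d$ and $|\partial T|\le\eps d$. Write $T=X^+\cup Y^-$. We call $T$ \emph{closed} if $X=Y$, and \emph{open} otherwise. Its \emph{entries} are the vertices of $X\setminus Y$, and its \emph{exits} are those of $Y\setminus X$. Since $e(S)\le|S|^2/4$, every $S\subseteq V(B)$ satisfies
\begin{equation}\label{eq:small}
|\partial S|\ge|S|\,(d-|S|/2-4\mu).
\end{equation}
So a non-empty set with at most $2\eps d$ boundary edges has more than $1.9d$ vertices. Applying this to the intersection and the differences of two blocks shows that distinct blocks are disjoint. Also, $d\cdot\big||X|-|Y|\big|\le|\partial T|$, so $|X|=|Y|$, and \eqref{eq:small} gives $|X|\ge d-5\mu$.

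We \emph{rewire} each closed block with $|\partial T|\le\mu$. Fix $z\in X$. Replace each edge $aw$ that enters $X$ with $w\ne z$ by $az$. To compensate, replace an unmodified edge $xz$ inside $X$ with $x\ne w$ by $xw$. Treat the edges leaving $X$ symmetrically. Call the modified edges and the boundary edges of these blocks \emph{special}.

The resulting multigraph $D'$ is loopless and $d$-regular, and its non-special edges form a simple graph. Each special edge has an end in a rewired block, and each vertex of such a block meets at most $2\mu$ special edges. So \eqref{eq:small} and its consequences still hold, and $D'$ has the same blocks as $D$.

Given an edge-colouring and a closed block, let $I_c$ be the number of edges of colour $c$ entering $X$ minus the number leaving $X$. Most of our work goes into the following statement.

\begin{proposition}\label{prop:main}
The bipartite double cover of $D'$ can be split into $d+1$ matchings such that every monochromatic cycle of $D'$ uses an edge inside a closed block, and every closed block with $|\partial T|>\mu$ satisfies
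\begin{equation}\label{eq:bal}
\sum_c\big(|I_c|/2-\one_{I_c\ne0}\big)\le0.
\end{equation}
\end{proposition}

To deduce the theorem we use two results on dense directed graphs with $N$ vertices. If all in-degrees and out-degrees are at least $N/2$, then there is a Hamilton cycle \cite{GH}. If $N$ is large and the graph is regular of degree at least $0.6N$, then it has a Hamilton decomposition \cite{KO}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the colouring from Proposition~\ref{prop:main}, uncolour all edges inside closed blocks, and undo the rewiring. A colour enters and leaves a rewired block at most once. So every colour is a linear forest in $D$, and \eqref{eq:bal} holds for all closed blocks. We now colour the closed blocks one at a time, keeping every colour a linear forest.

Let $X$ be the vertex set of such a block in $D$. Then $d+1\le|X|\le1.25d$, where the lower bound holds because otherwise $|X|(d+1-|X|)\ge d$ edges would leave $X$. Put $h_c^\pm=\max(\pm I_c,0)+\one_{I_c=0}$. Since $\sum_cI_c=0$, inequality \eqref{eq:bal} gives $\sum_ch_c^+=\sum_ch_c^-\le|X|$.

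Let $\Gamma$ be a set of $\lfloor d/10\rfloor$ colours that includes all colours on boundary edges, and let $q=d+1-|\Gamma|$. Increase each pair $h_c^+,h_c^-$ with $c\in\Gamma$ by a common amount of at most $4$, so that $\sum_{c\in\Gamma}h_c^\pm=|X|-q$.

Consider the colours $c\in\Gamma$ in turn. Choose $h_c^+$ vertices of $X$ that will have no out-edge of colour $c$, and $h_c^-$ other vertices that will have no in-edge of colour $c$. We take vertices that meet no edge of colour $c$ and were not chosen for the same purpose before.

Consider the maximal paths of colour $c$ that meet $X$, including trivial ones. Call a start or an end \emph{free} if it lies in $X$ and was not just chosen for that role. As $h_c^+-h_c^-=I_c$, there are equally many free starts and free ends. So we can pair the paths having only a free start with those having only a free end. There is at least one pair. Regard each pair, and each path with a free start and a free end, as one vertex.

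The uncoloured edges inside $X$ from free ends to free starts now form a directed graph on at most $1.25d$ vertices with all degrees at least $0.8d$. Give colour $c$ to a Hamilton cycle of this graph. This creates no cycle in $D$, because the Hamilton cycle passes through a pair.

Afterwards, exactly $q$ vertices of $X$ have uncoloured out-degree $q-1$, and the others have $q$. The same holds for in-degrees. Adding one vertex makes the uncoloured graph $q$-regular, where $q\ge0.9d$. Take a Hamilton decomposition and delete the new vertex. This gives $q$ paths, which receive the remaining colours.
\end{proof}

From now on, $B$ denotes the bipartite double cover of $D'$.

\subsection{Hubs}

Among all partitions of $V(B)$ in which every block is a part, take one that minimises
\[
\#\{\text{edges between distinct parts}\}+\ph d\sum_{\text{parts }U}|U|\log_2|U|.
\]
The \emph{mass} of a part $Q$ is $m(Q)=e(Q)/d$. Each side of $Q$ has at least $m(Q)$ vertices. Parts of mass at least $(1-10^{-7})d$ are \emph{primary hubs}, and edges inside them are \emph{primary}. In particular, blocks are primary hubs. A part $Q$ is \emph{full} if $|\partial Q|\le\sqrt\ph\,d|Q|$.

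An entry $w$ of an open block is \emph{good} if $w^+$ meets at most $\psi d$ boundary edges of that block. Each block has at most $1/\psi$ other entries. Consider the edges that are not primary, not special, and do not end at a good entry. From these, repeatedly remove a subgraph $Q$ with at least two vertices in which every set $S$ of at most half of the vertices has at least $\psi d|S|$ boundary edges. We do this for as long as possible, and call the removed subgraphs \emph{secondary hubs}. They have at least $\psi d$ vertices on each side, and each vertex lies in at most $1/\psi$ of them. Edges in no hub are \emph{loose}.

\begin{lemma}\label{lem:hubs}
Full parts are primary hubs, and the following hold for an absolute constant $c>0$.
\begin{enumerate}[(a)]
\item In every hub, each set $S$ of at most half of its vertices has at least $\ph d|S|$ boundary edges within the hub.
\item The adjacency matrix of the non-primary edges has norm at most $(1-3c)d$.
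\item There is a set of \emph{thin} edges whose adjacency matrix has norm at most $5\sqrt{\psi L}\,d$, such that of any two consecutive loose edges of $D'$ at least one is thin.
\item For every $S\subseteq V(B)$ there is a union $S^*$ of full parts with $|S\triangle S^*|\le\ph^{1/3}|S|+|\partial S|/(\ph^2d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For blocks, (a) holds with $0.3$ in place of $\ph$ by \eqref{eq:small}. Splitting any other part decreases $\sum|U|\log_2|U|$ by at least the size of the smaller piece. So minimality gives (a), in fact for all parts.

Let $e_\times(S)$ count the edges inside $S$ that join distinct parts. Let $e_\circ(S)$ count the edges of $\partial S$ that lie within a part. We claim that
\begin{equation}\label{eq:her}
e_\times(S)\le e_\circ(S)+2\ph Ld|S|.
\end{equation}
If $S$ avoids all blocks, this follows from minimality, by making $S$ a new part. A block $T$ that meets $S$ adds at most $\eps d$ to the left side. It adds more than this to the right side, through the first term if $T\not\subseteq S$ and through the second otherwise.

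Let $U$ be a part that is not primary, and let $Z\subseteq U$. Then $Z$ spans a simple bipartite graph, so $2e(Z)\le|Z|\sqrt{e(Z)}\le(1-10^{-8})d|Z|$. In particular, $U$ is not full. Now suppose that $S$ spans $(d|S|-k)/2$ non-primary edges. Then $k\ge|\partial S|$, so \eqref{eq:her} gives
\[
d|S|-k\le2k+4\ph Ld|S|+(1-10^{-8})d|S|.
\]
Hence $k=\Omega(d|S|)$, and (b) follows from (F2).

A graph on $N$ vertices with more than $\psi dN\log_2N$ edges has a subgraph of the kind removed above, as one sees by splitting along sparse cuts and using induction. So the edges left over in that process can be oriented with out-degrees at most $4\psi Ld$. Call a loose edge thin if it does not end at a good entry, or if it starts at one. Thin edges are left over, special, or boundary edges at $w^+$ for a good entry $w$. They can be oriented with out-degrees at most $6\psi Ld$, and (c) follows from (F3).

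For (d), let $S'$ be the union of the parts with more than half of their vertices in $S$. Then $|S\triangle S'|\le|\partial S|/(\ph d)$ and $|\partial S'|\le2|\partial S|/\ph$. By \eqref{eq:her}, the parts $U\subseteq S'$ satisfy $\sum_U|\partial U|\le|\partial S'|+4\ph Ld|S'|$. Dividing by $\sqrt\ph\,d$ bounds the total size of those that are not full. Remove them to get $S^*$.
\end{proof}

\subsection{Removing one colour}\label{sec:one}

For a primary hub $Q$, let $S_Q$ be the set of vertices of $B$ with more than $d/2$ edges to $Q$. If $Q$ is a block, then $S_Q=Q$. Apply Lemma~\ref{lem:abs} to $D'$, the edge sets $\partial S_Q$, and the sides of the primary hubs. We start with $H=B-R$ and $r=d+1-\rho$. In each round we remove a matching from $H$ and decrease $r$ by one, until $r=r_*$.

All degrees of $H$ will be $r$ or $r-1$, and vertices of degree $r-1$ are \emph{tokens}. Let $x_e=1/r$ for $e\in H$, and $x_e=0$ otherwise. We maintain the following.
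\begin{enumerate}[(H1)]
\item Let $E$ be the set of all edges, of non-primary edges, of thin edges, or of the edges of one hub. For $e=uw$, let $F_e$ be $f(u)g(w)$ or $(f(u)-f(w))^2$, where $f$ and $g$ are unit vectors, non-negative in the first case. Then
\[
\sum_{e\in E}F_ex_e=(1\pm L^{-1/2})\sum_{e\in E}F_e/d\pm\zeta.
\]
\item If $r\ge d/L$ and $|\partial S_Q|\ge\mu$, then $x(\partial S_Q)=(1\pm\frac12)|\partial S_Q|/d$.
\item Every primary hub $Q$ has at least $10^{-7}m(Q)$ tokens on each side.
\end{enumerate}

By (H1), every set $S$ satisfies
\begin{equation}\label{eq:cut}
|\partial S|/(2d)-\zeta|S|\le x(\partial S)\le2|\partial S|/d+\zeta|S|.
\end{equation}
Lemma~\ref{lem:hubs} also transfers to the weights $x$. The non-primary edges have norm at most $1-2c$. The weighted adjacency matrix $A$ of the loose edges, indexed by $V(D')$, satisfies $\|A^2\|\le\psi^{1/3}$. Each hub has weighted degrees at least $\ph/3$, or $\psi/3$ if it is secondary. By (F1), its second Laplacian eigenvalue is at least $\ph^2/3$.

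We now construct the random matching $M$ in five steps. If an event of high probability fails, we abandon the whole process. This changes expectations by $n^{-\omega(1)}$, which we ignore. A quantity is \emph{negligible} if it is at most $(L/\ph)^{\cO(1)}r^{-1/2}$. Such quantities are $\ll\zeta^3$.

\textbf{Step 1: currents.} If $r<0.9d$, put $x^1=x$. Otherwise, give each primary hub an independent uniform sign $s_Q$. If $v$ lies in the primary hub $Q$ and has $k$ edges of $B$ inside it, put $\kappa_v=k/(10d^2)$ and $s_v=s_Q$. For all other vertices put $\kappa_v=s_v=0$. Let $f$ solve
\begin{equation}\label{eq:harm}
\sum_{e=vw}x_e(f(v)-f(w))=\kappa_v(s_v-f(v))\qquad\text{for all }v.
\end{equation}
Every component of $H$ meets a primary hub, by \eqref{eq:cut} and Lemma~\ref{lem:hubs}(d). So $f$ exists and is unique, and $|f|\le1$ by the maximum principle. For $e=u^+w^-$, put $x^1_e=x_e(1+(f(u^+)-f(w^-))/4)$. Then $x/2\le x^1\le3x/2$ and $\ev x^1=x$.

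Let $y^1_v=1-\sum_{e\ni v}x^1_e$. Outside the primary hubs, this is $1/r$ for tokens and $0$ otherwise. In general, $|y^1_v|\le2/r$. For a primary hub $Q$, let $\nu_Q$ be the number of its tokens in $V^+$ minus the number in $V^-$, divided by $r$. Then
\[
y^1(Q\cap V^+)-y^1(Q\cap V^-)=\nu_Q+w_Q,\qquad\text{where}\quad w_Q=-\frac14\sum_{v\in Q}\kappa_v(s_Q-f(v)),
\]
and $w_Q=0$ if $r<0.9d$. Note that $w_Q$ is a linear combination of the signs, and $|w_Q|\le m(Q)/(10d)$.

\textbf{Step 2: links.} Every secondary hub is a \emph{source}. If $r\ge d/2$, so is every open block with at least $c^2d/100$ exits. From each source we start $L^2$ directed random walks in $H$. For a secondary hub, the first edge is a uniformly random edge of $H$ in the hub. For a block, we pick a random exit and then a random edge of $H$ inside the block that ends there. Each walk continues along uniformly random out-edges, and stops once it has traversed a further primary edge. We say that it \emph{ends in} the hub of that edge.

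The transition matrix along non-primary edges has norm at most $1-c$. So with high probability a walk has at most $L^2$ edges. The sources are edge-disjoint and $H$ is almost regular. So if we take one walk from each source, then the expected number of them that use a given edge as their $i$-th edge is $\cO(1/(\psi^2dr))$ for each $i\le L^2$.

We choose the walks in turn, conditioning each to be a path with at most $L^2$ edges that avoids the earlier ones. As long as every vertex has at most $\Lambda$ edges of $H$ to vertices already used, this event has probability $1-o(1)$. By \eqref{eq:chern} and $1/\Lambda\ll\psi$, that bound holds throughout with high probability. Call the edges of these paths \emph{planted}, and likewise their ends in $B$. The conditional probabilities that a given edge is planted sum to at most $\Lambda/r^2$.

\textbf{Step 3: sampling.} Delete the planted vertices from $H$. Let $b_v\le2\Lambda/r$ be the $x^1$-weight that a remaining vertex $v$ loses. In this step, boundaries refer to the remaining graph. Keep each loose edge independently with probability $K/r$, and multiply its weight by $r/K$. Then delete a maximal family of edge-disjoint directed cycles of kept loose edges. Hub edges retain their weight $x^1$. Call the new weights $\hat x$. The following argument is in the spirit of \cite{GKK}.

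\begin{lemma}\label{lem:repair}
With high probability there are weights $x^2_e=(1\pm\beta)\hat x_e$ such that $y^2_v=1-\sum_{e\ni v}x^2_e$ equals $y^1_v+b_v\pm\beta/r$ for unplanted vertices in full parts, and equals $y^1_v$ for all other unplanted vertices.
\end{lemma}

\begin{proof}
For a non-empty set $S$ of unplanted vertices, let $S_1$ consist of those in full parts, and let $\capa(S)=x^1(\partial S)+\beta|S_1|/r$. By \eqref{eq:cut}, the number of boundary edges of $S$ in $B$ is at most $4d(x^1(\partial S)+\zeta|S|)$. So Lemma~\ref{lem:hubs}(d) gives
\begin{equation}\label{eq:nonfull}
|S\setminus S_1|\le3\ph^{1/3}|S_1|+5\ph^{-2}x^1(\partial S).
\end{equation}
Hence $b(S\setminus S_1)\le\beta\capa(S)/10$. Moreover $\capa(S)\ge\beta/2$. This follows from \eqref{eq:small} if $|S|\le d$, and from \eqref{eq:nonfull} otherwise. The values $\capa(S)$ are the cut weights of a graph with one extra vertex. By Karger's bound, we may therefore take a union bound over all $S$ for events of probability $\exp(-\Omega(\beta^2K\capa(S)))$.

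The set $\partial S$ splits into two classes, according to the side of the end in $S$. By Chernoff's inequality, sampling changes the weight of each class by at most $\beta\capa(S)/50$, except with such a probability.

Let $p_C$ be the probability that a loose cycle $C$ is kept. For every loose edge $uw$,
\begin{equation}\label{eq:cyc}
\sum_{C\ni uw}p_C\exp(|C|)\le\frac{3K}r\sum_{i\ge1}(3K)^i(A^i)_{wu}\le\frac{\beta^2K}r,
\end{equation}
because $A_{wu}\le3\mu/r$ and $\|A^2\|\le\psi^{1/3}$. Let $Z$ count the edges of $\partial S$ on deleted cycles. Edge-disjoint cycles are kept independently, so
\[
\ev\exp(Z)\le\prod_C\Big(1+p_C\big(\exp(|C\cap\partial S|)-1\big)\Big)\le\exp(2\beta^2K\capa(S)).
\]
Thus, with high probability, the deleted edges of $\partial S$ have weight at most $\beta\capa(S)/50$ for all $S$.

Apply Lemma~\ref{lem:flow} with $c_e=\beta\hat x_e$, with $u_v=\beta/r$ in full parts, and with $u_v=0$ elsewhere. Changes of weight inside $S$ cancel in the signed demand of $S$. So this demand is at most $\beta\capa(S)/5$ in absolute value, while the available capacity is at least $\beta\capa(S)/2$.
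\end{proof}

For a primary hub $Q$, define $\Theta_Q=y^2(Q\cap V^+)-y^2(Q\cap V^-)$, where the sums run over unplanted vertices. We claim that
\begin{equation}\label{eq:theta}
\Theta_Q=\nu_Q+w_Q+n_Q,\qquad\text{where}\quad|n_Q|=\cO(\Lambda m(Q)/r)\quad\text{and}\quad\ev|n_Q|=\cO(\beta m(Q)/r).
\end{equation}
We always have $|Q|\le2m(Q)/\ph$. If $Q$ is not full, then $n_Q$ comes only from dropping $y^1_v$ at the $\cO(\Lambda|Q|/(\ph r))$ planted vertices of $Q$, and the claim is clear.

If $Q$ is full, then $|Q|\le3m(Q)$, which gives the first bound. Consider the effect of giving weight $1$ to planted edges and weight $0$ to the other edges at planted vertices. Up to $\pm\beta|Q|/r$, the term $n_Q$ is the resulting signed change of weight on $\partial Q$. Its expected absolute value is $\cO(\Lambda x(\partial Q)/r)=\cO(\Lambda\sqrt\ph\,|Q|/r)$, which gives the second bound.

\textbf{Step 4: rounding.} We form a network whose nodes are the unplanted vertices, the hubs, and a node $\infty$. Each unplanted vertex of $V^+$ sends one unit of flow, and each unplanted vertex of $V^-$ receives one. The arcs are as follows.
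\begin{itemize}
\item Each surviving loose edge is an arc with flow $x^2_e$.
\item Each vertex $v$ is joined to each of its hubs by an arc that carries the $x^2$-weight of $v$ in that hub, plus $y^2_v$ if the hub is primary.
\item Each token outside the primary hubs is joined to $\infty$ with flow $1/r$.
\item Each primary hub $Q$ sends the flow $\Theta_Q$, which may be negative, to $\infty$.
\end{itemize}

We round this flow as in \cite{GKPS}. While some arc is fractional, take a simple cycle of fractional arcs, ignoring directions. Push flow around it in one direction or the other until an arc becomes integral, choosing the probabilities so that the mean change is zero. At any node, a step changes at most two arcs, and by the same absolute amount.

In the end, every unplanted vertex is assigned to a loose edge, a hub, or $\infty$. For each hub, the vertices assigned to it on either side form a rounding in the sense of Section~\ref{sec:tools}. For a primary hub $Q$, the number assigned from $V^+$ minus the number from $V^-$ is an integer $I_Q\in\{\lfloor\Theta_Q\rfloor,\lceil\Theta_Q\rceil\}$ with conditional mean $\Theta_Q$. For a secondary hub this difference is zero.

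Now discard the first and the last edge of each planted path, and assign the two ends of each discarded edge to its hub. The remaining planted edges and the selected loose edges are put into $M$. They contain no cycle.

\textbf{Step 5: merging.} Introduce \emph{virtual} vertices of $D'$ and distribute their copies as follows. Each token assigned to $\infty$ is matched to one copy from the opposite side. Each primary hub $Q$ receives $|I_Q|$ copies on its smaller side. By flow conservation, this takes equally many copies from both sides. If we match the two sides of every hub arbitrarily, we get a permutation.

Declare cycles of this permutation equivalent if they use the same hub, and call the resulting classes \emph{clusters}. A cluster without a virtual vertex uses some hub, and therefore, by Step 2, a primary hub. Choose one of its primary hubs uniformly at random. Unless this hub is a closed block, give it both copies of a new virtual vertex. We call this a \emph{break} at the hub. Note that $Q$ can have a break only if $I_Q=0$.

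We now process the hubs $Q$ in turn. Remove the arbitrary matching of $Q$. Match its virtual copies one by one to random unplanted tokens assigned to $Q$ on the opposite side, each time excluding the at most one choice that would close a cycle. Let $X$ and $Y$ be the sets of still unmatched vertices assigned to $Q$ in $V^+$ and $V^-$. Following the current paths gives a bijection from $Y$ to $X$. We use it to identify $Y$ with $X$.

Let $\tilde x$ equal $x^2$ on edges of $Q$ between unplanted vertices, and $x^1$ on its other edges. Let $a_v\ge\ph/9$ be the $\tilde x$-degree of $v$, and let $P_{uw}=\tilde x_{uw}/(a_ua_w)$, where parallel edges are added up. We apply Lemma~\ref{lem:ham} to $P[X,Y]$ with $\gamma=\ph^2/20$ and $\delta=\zeta^3$, and put the resulting matching into $M$. Among parallel edges we choose in proportion to their weights.

Let us check the hypotheses. Since $\tilde x\ge x/3$, the matrix with entries $\tilde x_{uw}/\sqrt{a_ua_w}$ has $\sigma_2\le1-\ph^2/18$. An unplanted vertex $v$ is assigned to $Q$ with probability $a_v\pm\cO(\Lambda/r)$. By Lemma~\ref{lem:sub}, the submatrix of $P$ on the vertices assigned in the rounding has the required row sums, column sums, and $\sigma_2$, up to negligible errors.

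Suppose that $Q$ is primary and has $k$ tokens on one side. By (H3) and Lemma~\ref{lem:conc}, at least $\ph k/20$ of them are available. By \eqref{eq:theta}, only $\cO(\Lambda k/r)$ are needed. So each available token is matched to a virtual copy with probability $\cO(\Lambda/(\ph r))$. By \eqref{eq:chern}, these tokens carry negligible weight in every row and column of $P$. The same is true of the planted vertices. Removing or adding these rows and columns thus has a negligible effect, and Lemma~\ref{lem:ham} applies.

Processing $Q$ replaces the cycles through $Q$ by one cycle on their union. So in the end each cluster is a single cycle. We delete the virtual vertices. Then $M$ covers all vertices that are not tokens, and every cycle of $M$ uses an edge inside a closed block.

\begin{lemma}\label{lem:marg}
We have $\pr(e\in M)=(1\pm4\beta)x_e+\delta_e$, where $\delta_e=0$ for loose edges and $\sum_{e\ni v}|\delta_e|\le\zeta^2$ for all $v$.
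\end{lemma}

\begin{proof}
An edge of $H$ is planted with probability at most $\Lambda/r^2\le\beta x_e$. A loose edge meets a planted vertex with probability at most $2\Lambda/r$. If it is kept, then by \eqref{eq:cyc} it lies on a deleted cycle with probability at most $\beta^2$. As the rounding preserves means, the claim follows for loose edges.

For a hub $Q$, condition on Steps 1--3, and let $\xi_v$ indicate that $v$ is assigned to $Q$ in the rounding. Each step changes at most two of these coordinates, and by the same absolute amount. Hence $\sum_{w\ne u}|\operatorname{Cov}(\xi_u,\xi_w)|\le\operatorname{Var}\xi_u\le1$. So on the unplanted vertices, the matrix with entries $P_{uw}\ev(\xi_u\xi_w)$ differs from $\tilde x$ by a matrix with negligible absolute row and column sums.

Each vertex is planted or matched to a virtual copy with negligible probability. Lemma~\ref{lem:ham} adds an error of at most $\zeta^3$ for each of the at most $1+1/\psi$ hubs at a vertex. Finally, $\ev\tilde x_e=(1\pm\beta)x_e$.
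\end{proof}

\subsection{Saving tokens}

The next two lemmas show that hubs of mass close to $d$ do not need a break in every round. Suppose that $r\ge0.9d$. Let $f_Q$ solve \eqref{eq:harm} with $\one_Q$ in place of $s$, so that $0\le f_Q\le1$. Multiplying \eqref{eq:harm} by $f_Q(v)$ and summing shows that the coefficient of $s_Q$ in $w_Q$ is $-\cE_Q/4$, where
\[
\cE_Q=\sum_{v\in Q}\kappa_v(1-f_Q(v))=\sum_{e=uw}x_e(f_Q(u)-f_Q(w))^2+\sum_v\kappa_v(f_Q(v)-\one_Q(v))^2.
\]
In particular, $\ev|a+w_Q|\ge\cE_Q/4$ for every constant $a$.

\begin{lemma}\label{lem:energy}
Let $r\ge0.9d$. If $Q$ is a primary hub with $m(Q)\le1.2d$ that is not a block, then $\cE_Q\ge10^{-4}$. If $Q$ is a closed block with $|\partial Q|>\mu$, then $\cE_Q\ge|\partial Q|/(10d)$.
\end{lemma}

\begin{proof}
In both cases we may suppose that $\cE_Q<10^{-4}$. We use the following consequence of \eqref{eq:small}, \eqref{eq:cut}, and Lemma~\ref{lem:hubs}(d). If $S$ is non-empty and $x(\partial S)\le\max(\zeta|S|,1/10)$, then
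\begin{equation}\label{eq:closedset}
|S|\ge d,\qquad|S\triangle S^*|\le2\ph^{1/3}|S|,\qquad\kappa(S)=(1-o(1))|S|/(10d).
\end{equation}

Let $g=\min(f_Q,1-f_Q)$. Then $\sum_{e=uw}x_e(g(u)-g(w))^2+\sum_v\kappa_vg(v)^2\le\cE_Q$. We first show that $g<1/4$ everywhere. Expand the first sum and use the norm bound for the non-primary edges. The primary edges satisfy $2\sum x_eg(u)g(w)\le20d\sum_v\kappa_vg(v)^2$, so we get $c\|g\|_2^2\le(1+20d)\cE_Q$. Hence $\cO(d)$ vertices have $g\ge1/16$.

By the Cauchy--Schwarz inequality, the edges at these vertices satisfy $\sum x_e|g(u)-g(w)|=\cO(\sqrt d)$. So for some $\theta\in[1/16,1/8]$, the set $S=\{g\ge\theta\}$ has $x(\partial S)=\cO(\sqrt d)$. If $g(v)\ge1/4$ for some $v$, then most edges of $H$ at $v$ lead to $S$, and so $|S|\ge r/(6\mu)$. Now \eqref{eq:closedset} gives $\cE_Q\ge\kappa(S)/256>10^{-4}$, a contradiction.

Thus $S=\{f_Q>3/4\}$ satisfies $x(\partial S)\le4\cE_Q$. Also, $\kappa(S\triangle Q)\le2\cE_Q$. Every primary hub $Q'$ has $\kappa(Q')=m(Q')/(5d)\ge1/6$, and $\kappa(Q)\le1/4$. So $S$ is non-empty, and \eqref{eq:closedset} shows first that $|S|=\cO(d)$ and then that $S^*=Q$. Therefore $Q$ is full and $|S\triangle Q|=o(d/\mu)$.

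Every vertex has at most $4\cE_Qr$ edges of $H$ in $\partial S$, and at most $0.1d+1$ edges outside $H$. It follows that $S=S_Q$. If $|\partial S_Q|\ge\mu$, then (H2) gives $\cE_Q\ge|\partial S_Q|/(8d)$. This proves the second statement.

In the first case we get $|\partial S_Q|\le\eps d$, and also $|S_Q|\le(2+o(1))m(Q)\le2.5d$. So $S_Q$ is a block that meets $Q$. Since blocks are parts, $Q$ is a block, a contradiction.
\end{proof}

\begin{lemma}\label{lem:open}
If $r\ge d/2$, then each open block $T$ has a break with probability at most $3/4$.
\end{lemma}

\begin{proof}
It suffices to show that, with probability at least $1/2$, the cluster of $T$ contains a virtual vertex or another primary hub. Let $T_{\rm in}$ and $T_{\rm out}$ be the sets of entries and exits, and let $j$ be their common size. A walk from Step 2 that starts in $T$ or in a secondary hub can end in $T$ only if it uses an edge of $\partial T$ or arrives at an entry. The former has probability $\cO(L^2/(\psi^2r))=o(1)$. Let $N$ be the transition matrix along non-primary edges, so $\|N\|\le1-c$.

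First suppose that $j\ge c^2d/100$, so that $T$ is a source. Obtain $N'$ from $N$ by setting the rows in $T_{\rm in}$ and the columns in $T_{\rm out}$ to zero. The latter only removes edges of $\partial T$. Write the row vector $\sum_{i\ge1}\one_{T_{\rm out}}N'^i$ as $z+z'$, where $z$ is its restriction to $T_{\rm in}$. Then $z+z'=(\one_{T_{\rm out}}+z')N'$, and so
\[
\|z\|_2^2+\|z'\|_2^2\le(1-c)^2(j+\|z'\|_2^2).
\]
Hence $\|z\|_1\le(1-c)j$. Each walk from $T$ therefore ends in another primary hub with conditional probability at least $c/2$. With high probability, one of them does.

Now suppose that $j<c^2d/100$, and consider a walk from a secondary hub. Its first edge does not end at a good entry, so it ends in $T_{\rm in}$ with probability $o(1)$. If the walk arrives in a rewired block, then it ends there with probability $1-o(1)$. Discarding such walks, the head of the second edge equals any given vertex with probability at most $1/(r-1)$. So the walk arrives in $T_{\rm in}$ with probability at most
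\[
o(1)+\sqrt{j/(r-1)}\sum_{i\ge0}(1-c)^i\le1/4.
\]
With high probability, every secondary hub is therefore linked to a primary hub other than $T$.

With probability at least $1-3\eps$, all vertices of $T$ are assigned to $T$. In that case, pick a uniformly random exit and follow the selected loose edges from it until we reach a hub or a virtual vertex. We are done unless we reach $T$, which requires a path of loose edges from the exit to $T_{\rm in}$.

Edges from exits to entries are not special. So by Lemma~\ref{lem:marg}, such a path of length one occurs with probability at most $3j/d\le1/10$. A longer one is present in the sample with probability at most
\[
\frac1j\sum_{i\ge2}K^i\,\one_{T_{\rm out}}A^i\one_{T_{\rm in}}^T\le\sum_{i\ge2}K^i\|A^i\|=o(1).\qedhere
\]
\end{proof}

We can now analyse the whole process.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Properties (H1)--(H3) hold initially by Lemma~\ref{lem:abs}. We run the process until $r=r_*$ or one of them fails, and show that with high probability none fails. In one round, $x$ changes by $(x-\one_M)/(r-1)$. Note that $\sum1/(r-1)\le L$ and $\sum1/(r-1)^2=\cO(1/r_*)$, where the sums run over all rounds.

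\emph{Property} (H1). Fix one of the polynomially many sets $E$, and restrict the martingale $\sum(\one_M-\ev\one_M)/(r-1)$ to $E$. A matching has norm at most $1$. So by Azuma's inequality and its matrix version, the norm of this martingale and its sum at each vertex stay below $\zeta^2$ with high probability. Its contribution to $\sum_{e\in E}F_ex_e$ is then $\cO(\zeta^2)$, simultaneously for all choices of $F$.

By Lemma~\ref{lem:marg}, the expected change in a round is at most $(4\beta\sum_{e\in E}F_ex_e+\cO(\zeta^2))/(r-1)$ in absolute value. The initial error is $\cO(\rho/d)$. Summing over the rounds gives (H1) with the smaller errors $\cO(\beta L)$ and $\cO(\zeta^2L)$.

\emph{Property} (H2). Let $k=|\partial S_Q|\ge\mu$ and $r\ge d/L$. The set $S_Q$ cuts each hub into two pieces. By Lemma~\ref{lem:hubs}(a), the smaller pieces have at most $k/(\ph d)$ vertices in total, and they cover all hub edges in $\partial S_Q$. By \eqref{eq:chern}, at most $2Kk/r+L^2$ edges of $\partial S_Q$ are sampled, and at most $2\Lambda k/r^2+L^4$ are planted. So $M$ has at most $k/L^7$ edges in $\partial S_Q$.

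Their expected number is $(1\pm4\beta)x(\partial S_Q)\pm\zeta^2k/(\ph d)$. Thus the total drift of $x(\partial S_Q)$ is $o(k/d)$. Its martingale part has increments $\cO(k/(L^6d))$ and predictable variance $\cO(k^2/(L^6d^2))$, so it stays $o(k/d)$ by Freedman's inequality. Initially $x(\partial S_Q)=(1\pm o(1))k/d$, by Lemma~\ref{lem:abs}(b).

\emph{Property} (H3). In one round, a primary hub $Q$ spends $\max(I_Q,0)$ tokens in $V^+$ and $\max(-I_Q,0)$ tokens in $V^-$. A break costs one token on each side. If $Q$ is a block, then $|I_Q|\le|M\cap\partial Q|$, so the imbalances cost at most $\eps d$ in total. A closed block has no breaks. By Lemma~\ref{lem:open}, an open block has at most $0.9d$ breaks with high probability. So (H3) holds for blocks.

Let $Q$ be any other primary hub, and write $m=m(Q)$. By symmetry, assume that $\nu_Q\ge0$ initially. In one round, $\nu_Q$ changes by $(\nu_Q-I_Q)/(r-1)$. By \eqref{eq:theta}, this change is $\cO(\Lambda m/r^2)$ and has expectation $\cO(\beta m/r^2)$. Azuma's inequality shows that $\nu_Q\ge-\cO(\beta m/r)$ throughout. So $V^+$ never has more than $o(m)$ fewer tokens of $Q$ than $V^-$, and it suffices to consider $V^-$.

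Given $\Theta_Q$, the expected number of tokens spent in $V^-$ is at most $h(\Theta_Q)$, where
\[
h(t)=\begin{cases}\max(1,-t)&\text{if }t\le0,\\ \max(1-t,0)&\text{if }t\ge0.\end{cases}
\]
This function is non-increasing and $1$-Lipschitz. By \eqref{eq:theta}, the expected cost of a round is therefore at most $\ev h(w_Q)+\cO(\beta m/r)$. The actual cost is $\cO(\Lambda m/r)$. So with high probability, the total cost up to any time is at most $\sum\ev h(w_Q)+o(m)$. There are initially at least $(1-o(1))m$ tokens, and there are at most $d$ rounds.

If $m>1.2d$, we use $h(w_Q)\le1+|w_Q|$. The total cost is at most $d+m/100+o(m)\le0.9m$. If $m\le1.2d$, then $|w_Q|\le1$ and $w_Q$ is symmetric, so $\ev h(w_Q)=1-\ev|w_Q|/2$. By Lemma~\ref{lem:energy}, this is at most $1-10^{-4}/8$ in each of the first $0.09d$ rounds. So the total cost never exceeds $(1-10^{-6})d$. Since $m\ge(1-10^{-7})d$, property (H3) follows in both cases.

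With high probability, the process thus reaches $r=r_*$, having used $d+1-\rho-r_*$ colours. Lemma~\ref{lem:abs}(c) decomposes $R\cup H$ into $\rho+r_*$ linear forests, for a total of $d+1$ colours.

It remains to check \eqref{eq:bal} for a closed block $Q$ with $k=|\partial Q|>\mu$. In each round, the number $I_c$ of the current colour equals $I_Q$. By (H2) and Lemma~\ref{lem:abs}(b), the colours chosen after $r$ drops below $d/L$ contain $o(k)$ edges of $\partial Q$. So they contribute $o(k)$ to \eqref{eq:bal}.

Consider an earlier round, and let $p$ be the number of planted edges in $\partial Q$. By \eqref{eq:chern}, these numbers sum to $o(k)$ over all such rounds. Give planted edges weight $1$ and all other edges their weight $x^2$. Then $\Theta_Q$ is the weight entering the block minus the weight leaving it. By (H2) and \eqref{eq:chern}, the unplanted edges of $\partial Q$ have weight at most $1/2$. Hence $|\Theta_Q|\le p+1/2$ and $|I_Q|\le p+1$. So the round contributes at most $(p-\one_{I_Q\ne0})/2$ to \eqref{eq:bal}.

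Finally, let $r\ge0.9d$. Given the signs, each edge has expected weight $(1\pm4\beta)x^1_e$. So $\Theta_Q$ has conditional mean $\nu_Q+w_Q\pm\cO(\beta k/d)$. By Lemma~\ref{lem:energy},
\[
\pr(I_Q\ne0)\ge\ev\min(1,|\Theta_Q|)\ge\ev|\Theta_Q|-\ev p\ge\frac{\cE_Q}4-o(k/d)\ge\frac k{50d}.
\]
Since $k>\mu$, with high probability $I_Q\ne0$ in $\Omega(k)$ rounds. This outweighs all the positive contributions, and \eqref{eq:bal} follows.
\end{proof}

\section{Open problems}\label{sec:open}

The lower bound on $d$ enters our proof in two ways. We take union bounds over all vertices, and the hubs only expand at a rate of $(\log n)^{-\cO(1)}$, so that the switches have polylogarithmic size. The second issue seems to be the more serious one, since a bipartite double cover of large girth contains no small switches.

\begin{problem}
Is there a constant $d_0$ such that every directed $d$-regular graph with $d\ge d_0$ has linear arboricity $d+1$?
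\end{problem}

Our colours spend tokens both to cross sparse cuts and in the absorber, so the proof does not produce cycle-factors. It would be interesting to know whether the result of \cite{C1} has an optimal version for decompositions.

\begin{problem}
Can every directed $d$-regular graph on $n$ vertices be decomposed into $d$ cycle-factors with $\cO(n)$ cycles in total?
\end{problem}

\end{document}
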